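\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.4cm]{geometry}

\newcommand\la{\lambda}
\newcommand\T{\theta}
\newcommand\ve{\varepsilon}
\newcommand\s{\mathfrak s}
\newcommand\z{\mathfrak z}
\newcommand\vv{\mathfrak v}
\newcommand\nn{\mathfrak n}
\newcommand\kk{\mathfrak k}
\newcommand\cc{\mathfrak c}
\newcommand\dd{\mathfrak d}
\newcommand\so{\mathfrak{so}}
\newcommand\cA{\mathcal A}
\newcommand\cN{\mathcal N}
\newcommand\cS{\mathcal S}
\newcommand\cE{\mathcal E}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\Ker{Ker}
\DeclareMathOperator\Ric{Ric}
\DeclareMathOperator\Span{Span}
\DeclareMathOperator\Sym{sym}
\DeclareMathOperator\Skew{skew}
\DeclareMathOperator\im{Im}
\DeclareMathOperator\re{Re}
\newcommand\<{\langle}
\renewcommand\>{\rangle}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem*{conj}{Lichnerowicz Conjecture}
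\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title{Harmonic manifolds of dimension $n\not\equiv 3 \pmod 4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A complete Riemannian manifold $M^n$ is called \emph{harmonic} if its volume density in geodesic polar coordinates is a function of the radius alone. A.~Lichnerowicz conjectured that harmonic manifolds are flat or rank-one symmetric. This is true for $n\le5$, while the nonsymmetric Damek--Ricci spaces are homogeneous counterexamples, the first of them in dimension $7$. We prove that there are no other simply connected counterexamples when $n\not\equiv3\pmod 4$ or $n\le10$. In particular, every harmonic manifold of even dimension is locally homogeneous, and the Lichnerowicz Conjecture holds in dimensions $6$, $8$, $9$ and $10$.
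\end{abstract}

\section{Introduction}

Let $M^n$ be a complete connected Riemannian manifold with the curvature tensor $R$ and the \emph{Jacobi operator} $R_X=R(X,\cdot)X$. Along a unit speed geodesic, in a parallel orthonormal frame of the normal bundle, the Jacobi operator is a symmetric matrix $R(t)$ of size $n-1$. Let $\cA(s,t)$ be the solution of $\partial_t^2\cA+R(t)\cA=0$ with $\cA=0$ and $\partial_t\cA=I$ at $t=s$.

\begin{definition}
The manifold $M^n$ is called \emph{harmonic} if $\det\cA(s,t)=\T(t-s)$, where the function $\T$, the \emph{density}, is the same for all geodesics.
\end{definition}

Two-point homogeneous spaces are clearly harmonic. The question whether they are locally the only examples goes back to \cite{Li}.

\begin{conj}
A harmonic manifold is flat or locally rank-one symmetric.
\end{conj}

The Conjecture is known for $n\le5$ \cite{Li,W,Nh}, for compact simply connected manifolds \cite{Sz}, and for compact manifolds which have negative curvature \cite{BCG}, no focal points, or a Gromov hyperbolic fundamental group \cite{K}. In general it is false: Damek and Ricci \cite{DR} found nonsymmetric harmonic solvable Lie groups of dimensions $7,11,12,13,\dots$. Heber \cite{H} showed that there are no further homogeneous examples. What remains is to decide whether every harmonic manifold is locally homogeneous (see \cite[Ch.~4.5]{BTV}, \cite{K}), a question left open by these results in every dimension $n\ge6$.

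We answer it in three quarters of all dimensions:

\begin{theorem*}
Let $n\not\equiv3\pmod4$ or $n\le10$. Then a simply connected harmonic manifold of dimension $n$ is flat, rank-one symmetric, or homothetic to a Damek--Ricci space.
\end{theorem*}

The Theorem and its proof give:

\begin{corollary*}
1) The Lichnerowicz Conjecture holds in dimension $n$ if and only if there is no nonsymmetric Damek--Ricci space of dimension $n$. In particular, it holds for $n=6,8,9,10$.

2) A harmonic manifold of any dimension whose sectional curvature is bounded above by a negative constant is locally rank-one symmetric.
\end{corollary*}

For $n=11,15,19,\dots$ the classification remains incomplete. We show that a nonhomogeneous example would have to approach, along an open set of rays, the Damek--Ricci space whose nilradical has a two-dimensional centre. We do not exclude this possibility.

Our plan is modelled on Nikolayevsky's treatment of Osserman manifolds \cite{N8,N16}: first find a Clifford structure, then apply the Bianchi identities. For a harmonic manifold the Clifford structure is found at infinity, by continuing Jacobi fields to complex time. In this step we use ideas of Lempert and Sz\H oke \cite{LS}, Calabi \cite{C} and Mok \cite{M}, and a complex version of the classical analysis of the first conjugate locus (\cite[Ch.~5,~6]{B}, \cite{Sz}).

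In Section~\ref{s:2} the Theorem and the Corollary are reduced to two Propositions. Section~\ref{s:3} derives the first of them from two Lemmas, which are established in Section~\ref{s:4}. The second Proposition occupies Section~\ref{s:5}.

\section{Damek--Ricci ends. Proof of the Theorem}\label{s:2}

\begin{definition}
Let $\vv$ and $\z$ be Euclidean spaces of dimensions $m,q\ge1$, and let $Z\mapsto J_Z$ be a linear map $\z\to\so(\vv)$ with $J_Z^2=-\|Z\|^2I$. The \emph{Damek--Ricci algebra} is the orthogonal sum $\s=\mathbb RA\oplus\nn$, $\nn=\z\oplus\vv$, where $\|A\|=1$, $\z$ is central in $\nn$, $[\vv,\vv]\subset\z$, and
$$
[A,Z]=Z,\qquad [A,V]=\tfrac12V,\qquad \<[V,W],Z\>=\<J_ZV,W\>\qquad (Z\in\z,\ V,W\in\vv).
$$
The corresponding simply connected group with the left-invariant metric is a \emph{Damek--Ricci space}.
\end{definition}

We fix an orthonormal basis $Z_1,\dots,Z_q$ of $\z$ and write $J_i=J_{Z_i}$, $J_{ij}=J_iJ_j$. The following can be found in \cite{BTV}. A Damek--Ricci space is harmonic, with the density
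\begin{equation}\label{e:theta}
\T(r)=2^{m+q}\sinh^{m+q}(r/2)\cosh^q(r/2).
\end{equation}
For $q=2,\dots,8$ the number $m$ is a multiple of $4,4,8,8,8,8,16$, respectively, and always $m\ge2^{[q/2]}$. There are finitely many Damek--Ricci spaces in each dimension. The symmetric ones are those with $q=1$, with $q=3$ and $J_1J_2J_3=\pm I$, and with $(m,q)=(8,7)$. They are the complex, the quaternionic and the Cayley hyperbolic spaces. We also need three general facts.

\begin{fact}[{\cite[Ch.~6]{B}, \cite[Sec.~2]{AS}}]\label{f:1}
A harmonic manifold is Einstein and analytic. For unit vectors $X$, the numbers $\Tr R_X$, $\Tr R_X^2$ and $\Tr(32R_X^3-9R_X'^2)$ are constants, given by Taylor coefficients of $\T'/\T$; here the prime on $R_X$ is the derivative along the geodesic. A noncompact simply connected harmonic manifold has no conjugate points.
\end{fact}

\begin{fact}[{\cite[Corollary 1.2]{H}}]\label{f:2}
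A simply connected homogeneous harmonic manifold is flat, rank-one symmetric, or homothetic to a Damek--Ricci space.
\end{fact}

\begin{fact}[\cite{PTV}]\label{f:3}
A Riemannian manifold on which all scalar invariants of $R,\nabla R,\nabla^2R,\dots$ are constant is locally homogeneous.
\end{fact}

Let $M$ be noncompact, simply connected and harmonic. Take polar coordinates $(t,v)$ about a point $o$, with $v$ in a domain $U$ of the unit sphere, and put $x=e^{-t}$. We call a function on $\{t>t_0\}\times U$ \emph{regular} if, for some even $p$, it is an analytic function of $(x^{1/p},v)$ up to $x=0$.

\begin{definition}\label{d:end}
The manifold $M$ has an \emph{end of type} $\s$ if some set $\{t>t_0\}\times U$ carries an orthonormal frame, identifying the tangent spaces with $\s$, with the following properties. The field $A$ is $-\partial_t$. The other fields are tangent to the spheres $t=\mathrm{const}$, and their coordinates are $x^{1/2}$ times regular functions. The structure functions are regular, and at $x=0$ they equal the structure constants of $\s$.
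\end{definition}

Derivatives of a regular function along such a frame vanish at $x=0$. So the components of every $\nabla^kR$ are regular and converge to those of $\s$.

\begin{proposition}\label{p1}
Let $M$ be a noncompact simply connected harmonic manifold of nonconstant curvature. After a rescaling, $M$ has an end whose type is a Damek--Ricci algebra $\s$.
\end{proposition}

\begin{proposition}\label{p2}
Let $M$ and $\s$ be as in Proposition~\ref{p1}.

\emph{(a)} If $\s$ is symmetric, then so is $M$.

\emph{(b)} If $\s$ is not symmetric, and $q\ge3$ or $(m,q)=(4,2)$, then $M$ is homogeneous.
\end{proposition}

\begin{proof}[Proof of the Theorem and the Corollary]
The compact case is Szab\'o's theorem \cite{Sz}, so let $M$ be as in Proposition~\ref{p1}. If $q=2$, then $n=m+3\equiv3\pmod4$, and the assumption gives $m=4$. Thus Proposition~\ref{p2} always applies, and the Theorem follows from Fact~\ref{f:2}.

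In each dimension not covered by the Theorem there is a nonsymmetric Damek--Ricci space, with $q=2$. This gives 1). In 2) the space $\s$ associated to the universal cover has negative curvature. Such a Damek--Ricci space is symmetric \cite{D}, and we apply Proposition~\ref{p2}(a).
\end{proof}

\section{Proof of Proposition~\ref{p1}}\label{s:3}

Along a geodesic, let $C$ and $S$ be the matrix solutions of the Jacobi equation with $C(0)=S'(0)=I$ and $C'(0)=S(0)=0$. The matrices $F=C^{-1}S$, defined near $t=0$, and $H=S^{-1}C$, defined for all real $t\ne0$, are symmetric. The constancy of Wronskians gives
\begin{equation}\label{e:A}
\begin{gathered}
\cA(s,t)=S(t)C(s)^\top-C(t)S(s)^\top=S(t)\bigl(H(s)-H(t)\bigr)S(s)^\top,\\
F'=(C^\top C)^{-1},\qquad H'=-(S^\top S)^{-1}.
\end{gathered}
\end{equation}
Expanding $\det\cA$, we see that the translates of $\T$ span a finite-dimensional space, so $\T$ is an exponential polynomial \cite{Nh}. Let $\mathcal T$ be the complex algebra generated by these translates. Let $\tau$ be the smallest positive number with $\T(i\tau)=0$, and $\tau=\infty$ if there is none.

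\begin{lemma}\label{l:strip}
\emph{1.} For every geodesic, $F$ extends holomorphically to the strip $0<\im t<\tau/2$, and $\im F$ is positive definite there. The function $\T$ has no zeros with $0<\im r<\tau$.

\emph{2.} Let $H(t,v)$ be the matrix $H$ of the geodesic $\exp_o(tv)$, in an analytic orthonormal basis of $v^\perp$. For $v$ in some domain $U$, every entry of $H$ is a root of a nonzero polynomial with coefficients in $\mathcal T\otimes\mathcal O(U)$, where $\mathcal O(U)$ is the ring of analytic functions.
\end{lemma}

\begin{lemma}\label{l:refl}
Let $r_0$ be a zero of $\T$ with $\im r_0=\tau$. Then its order is at most $n-1$, and $\T(r_0+r)=\pm\T(r_0-r)$.
\end{lemma}

Suppose that $\tau\ge\pi$. As a function of $z=\tanh t$, the matrix $F$ is holomorphic with positive imaginary part in the upper half-plane, and is real on an interval around $0$. By the Nevanlinna representation, its Taylor coefficients $F_1,F_2,\dots$ are the moments of a nonnegative matrix measure, so the block matrix $(F_{i+j+1})_{i,j=0}^2$ is positive semidefinite. From \eqref{e:A},
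$$
F=z+\tfrac13(R+I)z^3+\tfrac1{12}R'z^4+\bigl(\tfrac15I+\tfrac13R+\tfrac2{15}R^2+\tfrac1{60}R''\bigr)z^5+\dots,
$$
with $R,R',R''$ taken at $t=0$. Eliminating the first block row and column we get
\begin{equation}\label{e:hankel}
\begin{pmatrix}\frac13(R+I)&\frac1{12}R'\\[2pt] \frac1{12}R'&\frac1{45}(R+I)(R+4I)+\frac1{60}R''\end{pmatrix}\ge0 .
\end{equation}
In particular, the sectional curvature is at least $-1$, which is the bound of \cite{LS}. If $\tau=\infty$, this holds after every rescaling. Then $M$ has nonnegative curvature and no conjugate points, and is flat. So we can rescale $M$ to have $\tau=\pi$.

Since $\T(-r)=\pm\T(r)$, Lemma~\ref{l:refl} shows that for every zero $r_0$ with $\im r_0=\pi$, the number $2r_0$ is a period of $\T^2$. One such zero is $i\pi$. Hence $\T(2\re r_0)=0$, and $\re r_0=0$ as there are no conjugate points. So the zeros of $\T$ are the even multiples of $i\pi$, of order $n-1$, and the odd multiples, of some order $q$ with $1\le q\le n-1$. By the Hadamard factorization and parity, $\T$ is given by \eqref{e:theta}, with $m=n-1-q$.

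The same function is $\det S$ for a constant matrix $R$ with the eigenvalues $-1$ and $-\frac14$ of multiplicities $q$ and $m$. The constants of Fact~\ref{f:1} are therefore those of this matrix. If $m=0$, the curvature is constant, so $m\ge1$.

The metric of the sphere of radius $t$ is $g_t=S^\top S=-(H')^{-1}$. By Lemma~\ref{l:strip} and \eqref{e:theta}, the entries of $H$ are algebraic over $\mathcal O(U)[x^{1/2}]$. After shrinking $U$, the leading coefficients and the discriminants of their minimal polynomials have no zeros with $x\ne0$ small, also for complex $x$ and $v$. So by the Puiseux theorem the entries of $g_t$ are regular up to a power of $x$. Shrinking $U$ again, the same is true for the upper triangular matrix $T$ with positive diagonal such that $g_t=T^\top T$, and for $T^{-1}$.

Differentiating $\det\cA$ in $s$ we get $\Tr H=\T'/\T$. Hence $\Tr g_t^{-1}=-(\T'/\T)'=O(x)$, and $T^{-1}=O(x^{1/2})$. As the curvature is at least $-1$ and there are no conjugate points, the shape operator of the sphere has norm at most $\coth t$ \cite{E}. It is the symmetric part of the triangular matrix $D=T'T^{-1}$. So $D$ is bounded and $T=O(x^{-1})$.

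Take the frame consisting of $A=-\partial_t$ and the columns $e_a$ of $T^{-1}$. The brackets $[A,e_a]$ are given by $D$. The brackets $[e_a,e_b]$ have coordinates $O(x)$, hence bounded length. So the structure functions are regular. At $x=0$ they define, for every $v\in U$, a metric Lie algebra $\s(v)=\mathbb RA\oplus\nn$, whose group is harmonic with the density $\T$, because all the $\nabla^kR$ converge.

The derivation $\mathrm{ad}_A=\lim D$ of $\nn$ has real eigenvalues, which are at least $\frac12$ as $T^{-1}=O(x^{1/2})$. So $\nn$ is nilpotent and $\s(v)$ is completely solvable. Isometric simply connected completely solvable groups have isomorphic metric Lie algebras \cite{Al,GW}. By Fact~\ref{f:2} and \eqref{e:theta}, $\s(v)$ is a Damek--Ricci algebra with the parameters $m,q$. These algebras form finitely many compact $\mathrm O(n-1)$-orbits. So, on a smaller $U$, a rotation of the $e_a$'s depending analytically on $v$ makes the limiting structure constants independent of $v$. \qed

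\section{Proof of Lemma~\ref{l:strip} and Lemma~\ref{l:refl}}\label{s:4}

\subsection{Proof of Lemma~\ref{l:strip}}

Put $Z=(I-iF)^{-1}(I+iF)$, so that $\im F>0$ exactly when the operator norm $\|Z\|$ is less than $1$. This holds for small $t$ with $\im t>0$. By \eqref{e:A},
\begin{equation}\label{e:Z}
\det\bigl(I-Z(t)Z(s)^*\bigr)=c(t)\overline{c(s)}\,(-2i)^{n-1}\T(t-\bar s),\qquad c=1/\det(C-iS).
\end{equation}

1. We use the extension argument of \cite{C}. For contractions $Z,W$ one has $1/\det(I-ZW^*)=\sum_k\Tr(Z^{(k)}W^{(k)*})$, where $Z^{(k)}$ is the $k$-th symmetric power. So the entries of all the matrices $cZ^{(k)}$ form a holomorphic map $f$ to $\ell^2$ with
$$
(-2i)^{n-1}\T(t-\bar s)\,\<f(t),f(s)\>=1 .
$$
The squared norms of the Taylor coefficients of $f$ at $t_0$ are the diagonal Taylor coefficients of $\<f(t),f(s)\>$ at $(t_0,t_0)$. In the strip $\T(t_0-\bar t_0)\ne0$, so the radius of convergence has a locally uniform positive lower bound. Hence $f$ continues to the whole strip. The displayed identity persists, and so $\T\ne0$ for $0<\im r<\tau$.

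The matrix $Z$ continues meromorphically. Wherever $c\ne0$, the convergence of $\sum_k\Tr(ZZ^*)^{(k)}$ forces $\|Z\|<1$. So $Z$ is holomorphic, and $\|Z\|<1$ everywhere by the maximum principle.

2. We first fix the geodesic and argue as in \cite{M}. Let $\mathcal Z$ be the Zariski closure of the curve $Z(t)$. By \eqref{e:Z}, the rational functions $\det(I-ZZ(s)^*)/\det(I-ZZ(s_0)^*)$ of $Z\in\mathcal Z$ restrict on the curve to fractions of elements of $\mathcal T$.

Suppose that the function field of $\mathcal Z$ is not algebraic over the subfield they generate. Then at some smooth point $Z_1\in\mathcal Z$ with $\|Z_1\|<1$ they are all annihilated by a tangent vector $\eta\ne0$. So $\Tr((I-Z_1W^*)^{-1}\eta W^*)$, a rational function of $\overline W$, is constant for $W$ on the curve, and hence on $\mathcal Z$. Differentiating it at $W=Z_1$ along $\eta$ gives
$$
\Tr\bigl((I-Z_1Z_1^*)^{-1}\eta\,(I-Z_1^*Z_1)^{-1}\eta^*\bigr)=0,
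$$
which is impossible. So the entries of $Z(t)$, and of $H(t)$, are algebraic over $\mathcal T$.

Now let $h(t,v)$ be an entry of $H$, and $\{\phi_j\}$ a countable basis of $\mathcal T$. For each $v$, some finite set of the functions $\phi_jh(\cdot,v)^k$ is linearly dependent. This is a closed condition on $v$, so by the Baire theorem one set works on an open set of $v$'s. Near a point where the rank of this set is maximal, Cramer's rule gives a linear relation with coefficients analytic in $v$. \qed

\subsection{Proof of Lemma~\ref{l:refl}}

Let $\delta(t,v)$ be the product of the leading coefficients and the discriminants of the minimal polynomials of the entries of $H$. Fix $v_0\in U$ with $\delta(\cdot,v_0)\not\equiv0$. Choose $a,b$ with $b-a=r_0$ and $\im b=-\im a=\tau/2$, and a simple arc from $a$ to $b$ which misses the zeros of $\delta(\cdot,v_0)$ and has its interior in $\{\re t>0,\ |\im t|<\tau/2\}$.

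Then $H$ continues holomorphically to the product of a neighbourhood of the arc and a complex neighbourhood of $v_0$, and $\det H'=\pm\T^{-2}$ there. So the metric $dt^2+g_t$ of $M$ continues to a nondegenerate holomorphic metric on this product. Consider its unit speed geodesics close to $v=v_0$, parametrized by their velocity at a real time on the arc. The real geodesics form a set of uniqueness among them. Hence $\det\cA(s,t)=\T(t-s)$ for all of them, and we can choose a real one, $\gamma$, near which $k=\dim\Ker\cA(a,b)$ is constant. Clearly $1\le k\le n-1$.

From now on $S$ and $H$ refer to $\gamma$. They continue along the arc, and $\im H(b)\le0\le\im H(a)$ by Lemma~\ref{l:strip}. The Jacobi fields vanishing at $a$ and $b$ are $Y(t)=S(t)(H(a)-H(t))\xi$, with $\xi\in\Ker(H(a)-H(b))$. Such a $\xi$ is annihilated by both $\im H(a)$ and $\im H(b)$, so this kernel is spanned by real vectors.

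For real $\xi\ne0$ in the kernel, the harmonic function $\im\xi^\top H(t)\xi$ is negative for $0<\im t<\tau/2$ and vanishes at $b$. By the Hopf lemma, $\re\xi^\top H'(b)\xi>0$. But $\<Y'(b),Y'(b)\>=-\xi^\top H'(b)\xi$ by \eqref{e:A}. So the complex metric is nondegenerate on the space of the vectors $Y'(b)$.

The map $u\mapsto\exp_{\gamma(a)}(r_0u)$, defined for complex unit vectors $u$ near $\gamma'(a)$, has constant rank. Its image is a germ of a submanifold $\Sigma$ of codimension $k+1$. The normal space to $\Sigma$ at $\gamma(b)$ is spanned by $\gamma'(b)$ and the $Y'(b)$'s, and so is nondegenerate. Therefore the normal exponential map of $\Sigma$ is locally biholomorphic, and its Jacobian $j$ equals $1$ on the zero section.

The final velocity $\nu(u)$ gives an immersion into the unit normal bundle of $\Sigma$, and the dimensions agree. Hence
$$
\T(r_0+r)=c(\nu)\,r^kj(r\nu),\qquad c(\nu)\ne0,
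$$
for $\nu$ in an open subset of the quadric $\<\nu,\nu\>=1$ in the normal space at $\gamma(b)$. So the order of the zero is $k$, the factor $c(\nu)$ is constant, and every homogeneous Taylor component of $j$ is constant on this subset. As $k\ge1$, the quadric is connected. So these components take the same values at $\nu$ and at $-\nu$, and the odd ones vanish. \qed

\section{Proof of Proposition~\ref{p2}}\label{s:5}

We identify bivectors with skew-symmetric operators, so that $\<\phi,\phi'\>=\frac12\Tr\phi^\top\phi'$ and $\<\phi,X\wedge Y\>=\<\phi X,Y\>$. An algebraic curvature tensor $E$ is viewed as the symmetric operator $X\wedge Y\mapsto E(X,Y)$. For tensors other than bivectors, $\|\cdot\|^2$ is the sum of the squares of all components. We put $X\odot Y=X\otimes Y+Y\otimes X$. For skew-symmetric $\beta,\beta'$,
$$
R_{\beta,\beta'}(\phi)=\tfrac12(\beta\phi\beta'^\top+\beta'\phi\beta^\top)+\<\beta,\phi\>\beta'+\<\beta',\phi\>\beta
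$$
is the algebraic curvature tensor with the Jacobi operator $\frac32\beta X\odot\beta'X$. Instead of $R$ we work with $B=-4R-R^1$, where $R^1$ is the curvature tensor of the unit sphere, and denote by $B^0$ its limit at $x=0$.

Both cases rest on the following Lemma.

\begin{lemma}\label{l:near}
Let $X$ run through a sequence of unit vectors along which $B_X|_{X^\perp}$ converges to an operator with the eigenvalues $3$ and $0$. Write $B_X|_{X^\perp}=(3I-\ve)\oplus a$ according to the two groups of eigenvalues. Then
\begin{equation}\label{e:ledger}
\ve\ge0,\qquad \Tr\ve=\Tr a=(\tfrac16+o(1))\|a\|^2,\qquad \|B_X'\|^2=(4+o(1))\|a\|^2 .
\end{equation}
If also $R_X''\to0$, then $\<\ve e,e\>\ge(\frac1{12}-o(1))\<B_X'e,y\>^2$ for $e$ in the first summand and unit $y$ in the second.
\end{lemma}

\begin{proof}
With the constants found in Section~\ref{s:3}, Fact~\ref{f:1} reads $\Tr B_X=3q$, $\Tr B_X^2=9q$ and $\|B_X'\|^2=\frac89\Tr B_X^2(3I-B_X)$. Both inequalities follow from \eqref{e:hankel}, where the lower right block tends to $\frac1{16}I$ on the second summand.
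\end{proof}

We call a plane \emph{extremal} if it is spanned by a unit vector $X$ for which $B^0_X$ has the eigenvalues $3$ and $0$, and a $3$-eigenvector of $B^0_X$. By \eqref{e:ledger}, on such a plane
\begin{equation}\label{e:extr}
\text{the sectional curvature of $B$ is }\ 3+O(\|B_X-B_X^0\|^2).
\end{equation}

\subsection{Case (a)}

For an algebraic curvature tensor $E$, let $\cS_E$ be the operator $h\mapsto(\sum_{k,l}E_{ikjl}h_{kl})$ on symmetric matrices; then $\Tr\cS_E\cS_{E'}=3\Tr EE'$. On a harmonic manifold $\Tr R^2$ is constant, and
\begin{equation}\label{e:cubic}
\|\nabla R\|^2=12\Tr R^3+4\Tr\cS_R^3+\mathrm{const},\qquad 27\|\nabla R\|^2=32(27\Tr R^3-\Tr\cS_R^3)+\mathrm{const}.
\end{equation}
These are the Lichnerowicz formula and the average of the third identity of Fact~\ref{f:1}; see \cite[Sec.~2]{AS}, where the two cubic invariants are $8\Tr R^3$ and $\Tr R^3+\Tr\cS_R^3$. It follows that $\Tr B^2$ and $\Psi(B)=27\Tr B^3-7\Tr\cS_B^3$ are constant on $M$. We claim that far out in the end, $B$ lies in the $\mathrm O(n)$-orbit of $B^0$. Then $\nabla R=0$ on an open set by \eqref{e:cubic}, and everywhere by analyticity.

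For $q=1,3$ we have $B^0=\sum_{i=1}^qR_{I_i,I_i}$, where the $I_i$'s define a complex or a quaternionic structure on $\mathbb R^n$. With $\sigma(\phi)=\sum_iI_i\phi I_i^\top$, we have $\sigma^2=(q-1)\sigma+q$ and $\cS_{B^0}=3\sigma$. For $q=7$ we have $B^0(\phi)=2\phi+\sum_{i=1}^9I_i\phi I_i$, where the $I_i$'s are anticommuting symmetric involutions \cite{NW}, and the eigenvalues of $B^0$ are $7$ and $-1$. In all three cases the eigenvalues of $\cS_{B^0}$ on traceless matrices are $3q$ and $-3$. For $q=7$ the first eigenspace is $\Span(I_i)$.

It follows that for Ricci-flat $E$,
$$
3\Tr (B^0)^2E=(2n+7-3q)\Tr B^0E,\qquad 3\Tr\cS_{B^0}^2\cS_E=27(q-1)\Tr B^0E;
$$
for $q=1,3$ we use here the Bianchi identity in the form $\Tr\sigma E=\sum_i\<E(I_i),I_i\>$. So for a suitable $\mu$, the orbit of $B^0$ consists of critical points of $\Psi(B)-\mu\Tr B^2$ among the tensors with the same Ricci tensor. The quadratic term at $B^0$ is
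$$
Q(E)=81\Tr B^0E^2-21\Tr\cS_{B^0}\cS_E^2-27(n+7-5q)\Tr E^2,
$$
and the tangent space to the orbit lies in its kernel.

Suppose the claim is false. Subtract from $B$ the nearest point of the orbit, normalize and pass to a limit. We get a Ricci-flat tensor $E$, not tangent to the orbit, with $Q(E)=0$. By \eqref{e:extr}, $E$ vanishes on all complex, quaternionic or Cayley lines, respectively.

Put $\phi_i=E(I_i)$ for $q=1,3$, and $\phi_i=\cS_E(I_i)$ for $q=7$. Taking traces in the last condition and using $\Ric E=0$, we find that $\sum c_i\phi_i$ anticommutes with $\sum c_iI_i$ for all $c_i$. So the $\phi_i$'s are an infinitesimal deformation of a Clifford module. Such deformations are trivial, hence $\phi_i=[\rho,I_i]$ for some $\rho\in\so(n)$. The matrix $\Tr\phi_iI_j$ is both symmetric and skew-symmetric, and so vanishes. Therefore $\phi_i$ lies in the $(-1)$-eigenspace of $B^0$, respectively in the $(-3)$-eigenspace of $\cS_{B^0}$. Subtracting from $E$ a multiple of $\rho\cdot B^0$, which also vanishes on the lines, we can assume that all $\phi_i=0$ and $\Tr E^2=1$.

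For $q=7$ we now have $\Tr\cS_{B^0}\cS_E^2=-9$ and $\Tr B^0E^2\ge-1$, so $Q(E)>0$.

Let $q=1,3$. Relative to $I_i$, split $E$ into the parts of types $(2,2)$, $(3,1)+(1,3)$ and $(4,0)+(0,4)$, and let $y_i$ and $z_i$ be the contributions of the first and the last to $\Tr E^2$. As the holomorphic sectional curvature is zero, $E_{\alpha\bar\gamma\beta\bar\delta}=\frac12E_{\alpha\beta\bar\gamma\bar\delta}$. Counting components, we get
$$
\Tr B^0E^2=\Tr\sigma E^2=-\sum\nolimits_i(\tfrac13y_i+z_i),\qquad \Tr\sigma\cS_E^2=3\sum\nolimits_i(y_i-z_i).
$$
Hence $\frac1{27}Q(E)=\sum_i(4z_i-8y_i)-(n+7-5q)$. For $q=1$ this is negative, as $n\ge4$. For $q=3$ we average over the choices of the basis $I_i$. A unit vector in the $\mathrm{Sp}(1)$-isotypic component of spin $0$, $1$ or $2$ has the mean value of $(y_i,z_i)$ equal to $(1,0)$, $(\frac13,0)$ or $(\frac15,\frac25)$. As $n\ge8$, we get $Q(E)<0$, unless $E$ has pure spin $2$. But in that case $\Tr\sigma E^2=-\frac75$, whereas $\sigma\ge-1$. So $Q(E)\ne0$ in every case, a contradiction. \qed

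\subsection{Case (b)}

We will show that, in suitable frames, $M$ agrees with $\s$ to every order in $x$.

Put $Z_0=A$, $J_0=I$, $\dd=\mathbb RA\oplus\z$ and $\Lambda=\mathrm{ad}_A|_\nn$. The indices $u,u'$ run from $0$ to $q$, and $i,j,k$ from $1$ to $q$. Let $\cc$ be the centralizer of the $J_i$'s in $\so(\vv)$, and $\kk$ the algebra of skew-symmetric derivations of $\s$. An element $\rho\in\kk$ acts on $\vv$ as $\frac12\sum_{i<j}\<\rho Z_i,Z_j\>J_{ij}$ modulo $\cc$.

Let $P=J_1J_2J_3$ if $q=3$, and $P=0$ otherwise. Define $K=(m+6-2q)I-(\Tr P)P$ on $\vv$, and
$$
\cN\phi=\sum\nolimits_uJ_u\phi J_u^\top+\sum\nolimits_i\<J_i,\phi\>J_i-\sum\nolimits_{i<j}\<J_{ij},\phi\>J_{ij}
$$
on $\so(\vv)$. The operator $\cN$ is symmetric. Since $\s$ is not symmetric, the list in Section~\ref{s:2} gives the first two of the following properties, and the others are immediate:
\begin{equation}\label{e:K}
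K>0,\qquad m\ge3q-11,\qquad \cN J_i=\tfrac12J_iK,\qquad \cN J_{ij}=-\tfrac12J_{ij}K .
\end{equation}

The Levi-Civita connection $\Gamma^0:\s\to\so(\s)$ of $\s$ is given by $\Gamma^0_A=0$ and
$$
\Gamma^0_VZ_u=-\tfrac12J_uV,\quad \Gamma^0_VW=\tfrac12\sum\nolimits_u\<J_uV,W\>Z_u,\quad \Gamma^0_ZA=-Z,\quad \Gamma^0_ZZ'=\<Z,Z'\>A,\quad \Gamma^0_ZV=-\tfrac12J_ZV .
$$
We call a tensor \emph{even} or \emph{odd} according to its behaviour under the automorphism which is $-I$ on $\vv$ and $I$ on $\dd$. The tensor $B^0$ is even. It equals $3R^1$ on $\dd$ and $\sum_iR_{J_i,J_i}$ on $\vv$, and $B^0(Z_u,V,Z_{u'},W)=\<(J_{u'}J_u^\top-\delta_{uu'}I)V,W\>$. The planes in $\dd$ and the planes $\Span(sA+V,\,sZ+J_ZV)$ are extremal. Geodesics of $\s$ tangent to $\mathbb RA\oplus\vv$ remain so, and $R'=R''=0$ along them by \eqref{e:ledger}.

We will rotate the frame of Definition~\ref{d:end} by matrices $\exp(x^\la\rho)$, where $\la\ge\frac12$ and $\rho:U\to\so(\s)$ is analytic. We also choose an auxiliary $\kk$-valued $1$-form $\psi$ whose components are regular and vanish at $x=0$. Write the Levi-Civita form as $\Gamma+\psi$, with $\Gamma=\Gamma^0+\gamma$, and put $\hat\nabla=d+\psi$, $f=d\psi+\psi\wedge\psi$. Then
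\begin{equation}\label{e:R}
-R(X,Y)=[\Gamma_X,\Gamma_Y]-\Gamma_{\Gamma_XY-\Gamma_YX}+(\hat\nabla_X\gamma)_Y-(\hat\nabla_Y\gamma)_X+f(X,Y).
\end{equation}
Differentiation along $A$ multiplies a leading term of order $x^\la$ by $\la$, and differentiation along $\nn$ raises the order by at least $\frac12$. A rotation adds to $\gamma_X$ the term
\begin{equation}\label{e:rot}
x^\la\bigl([\Gamma^0_X,\rho]+\Gamma^0_{\rho X}+\la\<X,A\>\rho\bigr)+o(x^\la).
\end{equation}

We say that the frame, together with $\psi$, has \emph{order} $\la>0$ if $\gamma$ and $f$ are $O(x^\la)$. It is \emph{normalized} if, in addition, $\gamma_A$ and $f(A,\cdot)$ are $o(x^{\max(1,\la)})$. We start with $\psi=0$ and make the frame parallel along $A$, by solving an analytic differential equation in $x^{1/p}$. This frame is normalized. Any frame of order $\la>1$ can be normalized as well. Indeed, the map $\rho\mapsto\la\rho+\Gamma^0_{\rho A}$ is then invertible, and adding $x^\la\psi_1$ to $\psi$, with $\psi_1(A)=0$, changes $f(A,X)$ by $x^\la\psi_1(\la X-\Lambda X)+o(x^\la)$.

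\begin{lemma}\label{l:weights}
Consider a normalized frame of order $\la$.

\emph{1.} If $\la\ne\frac12,1$, then it has a higher order.

\emph{2.} If $\la=1$, then the coefficients of $x$ in $\gamma$ and $f$ are even, and the latter lies in $\bigwedge^2\vv^*\otimes\kk$.

\emph{3.} If $\la=\frac12$, then, after a change of $\psi$ keeping the frame normalized, $f=o(x^{1/2})$ and $\gamma=x^{1/2}\xi+o(x^{1/2})$, with $\xi\in\vv^*\otimes\so(\vv)$.
\end{lemma}

\begin{proof}
We use the weight argument familiar from Cartan geometry. In this proof $\gamma$ and $f$ stand for the coefficients of $x^\la$ at a fixed $v$. The coframe and $\psi$ make up a $1$-form with values in $\mathfrak g=\s\rtimes\kk$, whose curvature has the leading coefficient $\kappa(X,Y)=\gamma_YX-\gamma_XY+f(X,Y)$. It determines $\gamma$ and $f$.

The Bianchi identity gives $d_\la\kappa=0$, where $d_\la=d+\la A^*\wedge$ and $d$ is the differential of $\mathfrak g$-valued cochains on $\s$. Give $\mathbb RA\oplus\kk$, $\vv$ and $\z$ the weights $0$, $\frac12$ and $1$. The operator $\mathcal L=d_\la i_A+i_Ad_\la$ multiplies a homogeneous cochain by $\la$ plus the weight of its values minus the weights of its arguments. By the normalization, $\upsilon=i_A\kappa$ is the operator $X\mapsto\gamma_XA$ in $\nn$. By \eqref{e:R}, the coefficient of $x^\la$ in $B_A$ is
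\begin{equation}\label{e:ric}
4(\la\upsilon-\Lambda\upsilon-\upsilon\Lambda),
\end{equation}
and the coefficient in $B_A'$ is $\la$ times this. If $\la>2$, then \eqref{e:ledger} gives $\upsilon=0$. So $\mathcal L\kappa=0$, and $\kappa=0$.

Let $\la\le2$. If $\la=\frac12$, consider for the moment only the even part of $\kappa$. Then $\upsilon=\mathcal L\beta$ for an operator $\beta$ in $\nn$, and $\kappa_0=\kappa-d_\la\beta$ is annihilated by $d_\la$, $i_A$ and $\mathcal L$. So $\kappa_0=0$, unless $2\la$ is an integer, in which case $\kappa_0$ has the parity of $2\la$.

For $\la=2$ we have $\kappa_0\in\bigwedge^2\z^*\otimes(\mathbb RA\oplus\kk)$. Closedness gives $\kappa_0([V,W],Z)=0$, so $\kappa_0=0$.

For $\la=\frac32$, the cochain $\kappa_0$ maps $\vv\otimes\z$ to $\mathbb RA\oplus\kk$ and $\bigwedge^2\z$ to $\vv$. Let $\rho_i\in\vv^*\cong\vv$ be any fixed scalar component of $\kappa_0(\cdot,Z_i)$. Closedness gives
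$$
\sum\nolimits_iJ_i\wedge\rho_i=0,\qquad [V,\kappa_0(W,Z)]-[W,\kappa_0(V,Z)]=\kappa_0([V,W],Z).
$$
The squared length of the $3$-form on the left is $(\frac m2-2)\sum_i\|\rho_i\|^2+\|\sum_iJ_i\rho_i\|^2$. So $\kappa_0=0$ for $m>4$. For $(m,q)=(4,2)$, identify $(\vv,J_{12})$ with $\mathbb C^2$ and $\z$ with $\mathbb C$. The bracket is then complex bilinear, and $\mathbb RA\oplus\kk$ acts on $\vv$ as $\mathbb RI\oplus\mathfrak u(2)$. By the first equation, $\kappa_0(V,Z)$ is a sum of a complex bilinear map and a map antilinear in both arguments. In the second equation, the terms antilinear in both $V$ and $W$ give $\kappa_0(\z,\z)=0$, and then the terms antilinear in $V$ show that $\kappa_0(V,Z)$ is complex bilinear. Its values are therefore complex scalars, and the same equation gives $\kappa_0=0$.

It remains to treat a parity component of the form $\kappa=d_\la\beta$. This is the leading coefficient for the coframe $(I+x^\la\beta)e^{t\Lambda}$ on the group of $\nn$. So the corresponding metric $dt^2+g_t$ satisfies, to first order, the Einstein equations
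$$
\Tr\mathcal U'+\Tr\mathcal U^2=\mathrm{const},\qquad \mathcal U'+(\Tr\mathcal U)\,\mathcal U=\Ric(g_t)+\mathrm{const}\cdot I,
$$
where $\mathcal U$ is the shape operator. Modulo skew-symmetric operators, write $\beta=\beta_0+\beta_1$, with $\beta_0$ even and symmetric, and $\beta_1:\vv\to\z$. Note that $\la<\Tr\Lambda$. As $\beta_1$ is a derivation, it does not change $\Ric(g_t)$, and the odd part of the second equation is $(\la+\frac12)(\Tr\Lambda+\frac12-\la)\beta_1=0$. The even parts are
$$
\la\Tr\beta_0=2\Tr\Lambda\beta_0,\qquad \la(\la-\Tr\Lambda)\beta_0-\la(\Tr\beta_0)\Lambda=\delta\!\Ric .
$$
For the bracket $\mu$ of a nilpotent algebra, $\Tr(\Ric\beta')=\frac14\<\beta'\cdot\mu,\mu\>$ \cite{La}. So $\Tr(\delta\!\Ric\beta')=\frac12\<\beta_0\cdot\mu,\beta'\cdot\mu\>$ for symmetric $\beta'$. Taking $\beta'=\Lambda$ gives $\Tr\beta_0=0$, and then $\beta'=\beta_0$ gives $\beta_0=0$. Thus $\beta$ is skew-symmetric, and $\kappa$ is produced by a rotation. As $\gamma_A=0$, \eqref{e:rot} gives $\beta=0$. This proves 1 and 2.

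Let $\la=\frac12$. We have shown that $\kappa$ is odd, so $a=o(x^{1/2})$ for $X=A$. Then \eqref{e:ledger} and \eqref{e:ric} give $\upsilon=0$. Hence $\mathcal L\kappa=0$, that is, $\kappa\in(\bigwedge^2\vv^*\otimes\vv)\oplus(\vv^*\otimes\z^*\otimes\z)$. So $\gamma_V\in\so(\vv)\oplus\so(\z)$, while $\gamma_Z$ is determined by the symmetric map $\gamma_ZZ'\in\vv$. By \eqref{e:R}, the coefficient of $x^{1/2}$ in $B(A,Z)$ is $-2\gamma_Z$. Apply \eqref{e:extr} to the planes $\Span(A+V,Z+J_ZV)$. The terms linear in $V$ give $\gamma_ZZ=0$, so $\gamma_Z=0$. Finally, the $\so(\z)$-part of $\gamma_V$ is removed by adding $x^{1/2}\psi_1$ to $\psi$, with $\psi_1\in\vv^*\otimes\kk$. As $\upsilon=0$, this changes $f(A,\cdot)$ by $o(x)$.
\end{proof}

Next we compute the curvature up to the order $x$ for a frame as in Lemma~\ref{l:weights}.3, allowing $\xi=0$. By \eqref{e:R}, the only components of $B-B^0$ of order $x^{1/2}$ are, up to the symmetries, $B(Z,X,Y,W)$ with $X,Y,W\in\vv$. Their coefficients are
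$$
N_Z(X;Y,W)=2\<[\xi_X,J_Z]Y,W\>.
$$
The cyclic sum of $N_Z$ vanishes by the first Bianchi identity. As $[\xi_X,J_Z]$ anticommutes with $J_Z$, it follows that for unit $Z$ the tensor $N_Z$ has type $(3,0)+(0,3)$ relative to $J_Z$. We write $N_i=N_{Z_i}$. Let $E$ be the coefficient of $x$ in $B$. The terms of $\gamma$ of order strictly between $\frac12$ and $1$ do not contribute to it.

For a unit $V\in\vv$, put $\nu_Z=N_Z(V;V,\cdot)$, and let $\nu_Z^\perp$ be its component orthogonal to $J_\z V$. The matrix $\<\nu_i,J_jV\>$ is skew-symmetric. The coefficients of $x^{1/2}$ in $B_V$ and in $B_V'$ are
$$
-\sum\nolimits_iZ_i\odot\nu_i\qquad\text{and}\qquad (\tfrac32+\tfrac12)\sum\nolimits_i\nu_i\odot J_iV=2\sum\nolimits_i\nu_i^\perp\odot J_iV,
$$
where the two terms come from $\xi_V\cdot B^0$ and $\Gamma^0_V\cdot(B-B^0)$. By Lemma~\ref{l:near}, $\Tr\ve=\frac x3\sum_i\|\nu_i^\perp\|^2+o(x)$, and the quadratic form $\ve$ at the projection of $J_ZV$ is at least $\frac x3\|\nu_Z^\perp\|^2+o(x)$. The traces agree, so this inequality is an equality. The second order perturbation formula for the eigenvalue $3$ now gives
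\begin{equation}\label{e:hol}
E(V,J_ZV,V,J_ZV)=-\tfrac13\|\nu_Z^\perp\|^2-\tfrac13\|\nu_Z-\nu_Z^\perp\|^2=-\tfrac13\|N_Z(V;V,\cdot)\|^2 .
\end{equation}

Let $\dot\gamma$ be the even part of the coefficient of $x$ in $\gamma$. By \eqref{e:extr}, $E$ vanishes on $\dd$, so $\dot\gamma_ZA=0$ as in \eqref{e:ric}. Changing $\psi$ by $x\psi_1$, with $\psi_1\in\z^*\otimes\kk$, we can assume that $\dot\gamma_Z$ vanishes on $\dd$. Write
$$
\dot\gamma_VZ_u=-\tfrac12(J_u\alpha-s_u)V,\qquad \dot\gamma_{Z_i}V=-\tfrac12c_iV,\qquad s_0=0,\quad c_i\in\so(\vv).
$$
Define the operators $E_{uu'}$ by $\<E_{uu'}V,W\>=E(Z_u,V,Z_{u'},W)$. Then \eqref{e:R} gives
\begin{equation}\label{e:mixed}
E_{00}=0,\qquad E_{0i}=E_{i0}=s_i,\qquad E_{ij}=[c_i,J_j]-J_is_j-J_js_i .
\end{equation}
As $E_{uu'}^\top=E_{u'u}$, the $s_i$'s are symmetric and $[c_Z,J_Z]=J_Zs_Z+s_ZJ_Z$. One side anticommutes and the other commutes with $J_Z$, so both vanish.

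Let $g_k$ be the automorphism of $\s$ which is $J_k$ on $\vv$, fixes $A$ and $Z_k$, and reverses the other $Z_i$'s. We say that an even tensor has \emph{class} $L\subset\{1,\dots,q\}$ if $g_k$ acts on it by $-1$ for $k\in L$ and by $1$ for $k\notin L$. Every even tensor is a sum of such components, and different classes are orthogonal. Put $l=|L|$. Polarizing the two equations just obtained, we see that the components of $s$ and $c$ of class $L$ have the form
$$
s_i=J_i\Theta,\quad c_i=0\quad(i\in L),\qquad\qquad s_i=0,\quad c_i=\tfrac12J_i\Xi\quad(i\notin L),
$$
with symmetric operators $\Theta=\Theta_L$ and $\Xi=\Xi_L$ of class $L$. We put $\Theta=0$ if $l=0$, and $\Xi=0$ if $l=q$.

Now take $X,Y\in\vv$ in \eqref{e:R}. The $\so(\z)$-part of $f(X,Y)$ is determined by $E(X,Y,Z_i,Z_j)=\<(E_{ij}-E_{ji})X,Y\>$, and it determines $f(X,Y)$ modulo $\cc$. We obtain $E|_\vv=\cE^\xi+\sum_L\cE_L$. Here $\cE^\xi(X\wedge Y)$ is the sum of $4([\xi_X,\xi_Y]-\xi_{\xi_XY-\xi_YX})$ and the terms with the derivatives of $\xi$. With $\alpha$ replaced by its component of class $L$, and modulo a map with values in $\cc$,
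\begin{equation}\label{e:gauss}
\begin{split}
\cE_L(\phi)\equiv\cN(\alpha\phi+\phi\alpha^\top)&-\sum_{i\in L}J_i(\Theta\phi+\phi\Theta)J_i^\top+2\sum_{i<j,\ i,j\in L}\<J_{ij}\Theta,\phi\>J_{ij}\\
&+\sum_{i\notin L}\<J_i,\phi\>J_i\Xi+\sum_{i<j,\ i,j\notin L}\<J_{ij}\Xi,\phi\>J_{ij}.
\end{split}
\end{equation}
By \eqref{e:mixed} and the Einstein condition,
\begin{equation}\label{e:ein}
\Ric(E|_\vv)=-2\sum\nolimits_Ll\,\Theta_L .
\end{equation}

Fix $k$, and let $X,Y,X',Y'$ be $(1,0)$-vectors relative to $J_k$. By the first Bianchi identity, the $(2,2)$-part $E^k$ of $E|_\vv$ is determined by \eqref{e:hol} and the components $E(X,Y,\bar X',\bar Y')$. We compute the latter, as in Gray's identity for almost K\"ahler manifolds \cite{G}.

By the type of $N_k$, only the term $\xi_{\xi_XY-\xi_YX}$ of $\cE^\xi$ contributes. By the cyclic identity it gives $\frac14\<N_k(\cdot\,;X,Y),N_k(\cdot\,;\bar X',\bar Y')\>$. The classes containing $k$ contribute nothing. For $k\notin L$, neither does the first line of \eqref{e:gauss}: on the $\phi$'s anticommuting with $J_k$, it anticommutes with $\phi\mapsto J_k\phi$. The second line contributes the same as the second sum in the next formula, which has type $(2,2)$ and zero holomorphic sectional curvature. Thus
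\begin{equation}\label{e:22}
E^k=G^k+\tfrac12\sum_{L\not\ni k}\ \sum_{j\notin L,\ j\ne k}\bigl(R_{J_j,J_j\Xi_L}+R_{J_{kj},J_{kj}\Xi_L}\bigr).
\end{equation}
Here, with $\hat N(X,Y)=\frac12(N_k(X;Y,\cdot)+N_k(Y;X,\cdot))$,
\begin{equation}\label{e:G}
\begin{split}
G^k(X,Y,\bar X',\bar Y')&=\tfrac14\<N_k(\cdot\,;X,Y),N_k(\cdot\,;\bar X',\bar Y')\>,\\
G^k(X,\bar X',Y,\bar Y')&=\tfrac12G^k(X,Y,\bar X',\bar Y')+\tfrac16\<\hat N(X,Y),\hat N(\bar X',\bar Y')\>.
\end{split}
\end{equation}
The term of class $L$ in the double sum of \eqref{e:22} has the Ricci operator $3(q-l-1)\Xi$. On the $\phi$'s commuting with $J_k$ it acts as
\begin{equation}\label{e:11}
\phi\mapsto\tfrac12\sum\nolimits_{j\notin L,\ j\ne k}J_j(\Xi\phi+\phi\Xi)J_j^\top .
\end{equation}

\begin{lemma}\label{l:half}
There exists a normalized frame of order greater than $\frac12$.
\end{lemma}

\begin{proof}
Take a frame as in Lemma~\ref{l:weights}.3. The type of $N_i$ gives $[\xi_{J_iX},J_i]=[\xi_X,J_i]J_i$. Taking the scalar product with $J_j$, $j\ne i$, we get $\<\xi_X,J_{ij}\>=\<\xi_{J_iX},J_j\>$. The left-hand side is skew-symmetric in $i,j$. It follows that $4\<\xi_X,J_j\>=\<J_jw,X\>$, for one vector $w\in\vv$ and all $j$.

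Rotate the frame by $\exp(-2x^{1/2}\Gamma^0_W)$, with $W:U\to\vv$. This rotation preserves $\Span(A,W)$, and the new $\gamma_A$ is $x\xi_W+o(x)$. So a further rotation by $\exp(-x\xi_W)$ restores the normalization. By \eqref{e:rot}, after the change of $\psi$ from Lemma~\ref{l:weights}.3, the operator $\xi_X$ changes by $-\frac12\cN(X\wedge W)$. So $w$ changes by $KW$. By \eqref{e:K} we can make $w=0$, and then
\begin{equation}\label{e:w}
N_i(X;\cdot,\cdot)\perp J_j,\ J_{ij}\qquad\text{for all $j\ne i$.}
\end{equation}
It is enough to show that $N=0$, as then $\xi$ takes values in $\cc$ and can be absorbed in $\psi$. For $m=4$ this follows from \eqref{e:w}, because $J_j$ and $J_{ij}$ span the skew-symmetric operators anticommuting with $J_i$.

Let $q\ge3$ and $\Xi=\Xi_\varnothing$. Put $T_V(X,Y)=N_k(X;Y,V)$. The cyclic identity gives $N_k(V;\cdot,\cdot)=-2\Skew T_V$, so by \eqref{e:G}
$$
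(\Ric G^k)(V,V)=\tfrac38\|T_V\|^2-\tfrac1{24}\|\Sym T_V+3\Skew T_V\|^2=\tfrac13\|\Sym T_V\|^2 .
$$
The trace of this form is $\frac14\|N_k\|^2$. Average \eqref{e:ein} and \eqref{e:22} over the group generated by the $g_i$'s. We find that $3(q-1)\Xi$ is minus the average of $\Ric G^k$. Hence, for every $k$,
\begin{equation}\label{e:Xi}
\Xi\le0,\qquad \|N_k\|^2=-12(q-1)\Tr\Xi .
\end{equation}

Let $\vv^\pm$ be the eigenspaces of $J_1J_2J_3$. On each of them $J_1,J_2,J_3$ generate the quaternions. We claim that $N_1,N_2,N_3$ vanish when all three arguments lie in $\vv^+$, or all in $\vv^-$. Complexify, and view $Z\in\Span(Z_1,Z_2,Z_3)$ as a binary quadratic form $\ell\ell'$. By its type, the restriction of $N_Z$ lies in a sum of copies of the module of binary cubics, and in each copy it belongs to $\Span(\ell^3,\ell'^3)$. But it is linear in $\ell'$, while $\ell^3,\ell'^3,\ell''^3,(\ell'+\ell'')^3$ are generically independent. So the coefficient of $\ell'^3$ vanishes, and similarly that of $\ell^3$.

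Let $(i,j,k)$ be a cyclic permutation of $(1,2,3)$. Write $e(\phi)=\<E(\phi),\phi\>$; for $\phi=J_k$ or $J_{ij}$, only the class $\varnothing$ contributes. Both $J_k$ and $J_{ij}$ commute with $J_k$, and they agree on one of $\vv^\pm$ and are opposite on the other. By \eqref{e:G} and the claim, $G^k$ contributes to $e(J_k)+e(J_{ij})$ the amount
$$
-\sum\nolimits_\pm\sum\nolimits_V\bigl(\tfrac16\|\Sym T_V|_{\vv^\pm}\|^2+\tfrac12\|\Skew T_V|_{\vv^\pm}\|^2\bigr)=-\tfrac1{12}\|N_k\|^2,
$$
where $V$ runs through an orthonormal basis of $\vv^\mp$. By \eqref{e:11}, the rest of \eqref{e:22} contributes $-2\Tr\Xi$. So by \eqref{e:Xi},
$$
e(J_k)+e(J_{ij})=(q-3)\Tr\Xi .
$$
On the other hand, $e(J_j)+e(J_{ij})$ depends only on $E^i$, and by \eqref{e:w} the tensor $G^i$ does not contribute. So \eqref{e:22} gives
$$
e(J_j)+e(J_{ij})=\tfrac12\bigl(m\Tr\Xi+\Tr P\,\Tr P\Xi\bigr).
$$
The cyclic sums of the two left-hand sides are equal. Therefore $\Tr\bigl(((m+6-2q)I+(\Tr P)P)\,\Xi\bigr)=0$. The first factor is positive definite, like $K$. So \eqref{e:Xi} gives $\Xi=0$ and $N=0$.
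\end{proof}

\begin{lemma}\label{l:one}
There exists a frame of order greater than $1$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{l:half} and \ref{l:weights}, we have a normalized frame of order $1$. Now $\xi=0$, so each $\cE=\cE_L$ is an algebraic curvature tensor, with zero holomorphic sectional curvature for every $J_k$. If such a tensor takes values in $\cc$, it is K\"ahler, and hence zero. So it suffices to make $\dot\gamma$ vanish; the coefficient of $x$ in $f$ then vanishes too.

Fix $L$, and put $h=\Sym\alpha$, $F=\Skew\alpha$. As $\cE$ is symmetric and $J_k,J_{ij}\perp\cc$, the operators $\cE(J_k)$ and $\cE(J_{ij})$ can be computed both from \eqref{e:gauss} and from its transpose.

First let $l<q$ and $k\notin L$. Comparing the Ricci operators in \eqref{e:ein} and \eqref{e:22}, we get
\begin{equation}\label{e:ThXi}
3(q-l-1)\Xi=-2l\Theta .
\end{equation}
If $l=0$, then $\Xi=0$. If $l=q-1$, then $\Theta=0$, and $c_k\in\cc$ can be absorbed in $\psi$, so again $\Xi=0$. Now for all $l<q$, the transpose of \eqref{e:gauss} gives $\cE(J_k)=J_k(\Sym(K\alpha)+2l\Theta)$, while \eqref{e:11} gives $\cE(J_k)=\frac23lJ_k\Theta$. Thus
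\begin{equation}\label{e:Ka}
\Sym(K\alpha)=-\tfrac43l\Theta .
\end{equation}

\emph{The case $1\le l\le q-2$.} Take $i\in L$ and distinct $j,k\notin L$. Computing $\cE(J_{ij})$ in the same two ways gives $\Skew(K\alpha)=0$. So $\alpha=-\frac43lK^{-1}\Theta$ and $h=-\frac43lb\,\Theta$, where $b>0$, and $b=(m+6-2q)^{-1}$ for $q>3$. Let $\pi$ be the orthogonal projection onto the line spanned by $\prod_{j\notin L}J_j$ if $l=q-3$, and $\pi=0$ otherwise. Computing $\cE(J_k)$ from \eqref{e:gauss} itself, we get
$$
(4l+6-2q-m\pi)h+\tfrac m2(1+\pi)\Xi=\tfrac83l\,\Theta .
$$
Take the scalar product with $\Theta$. The first term gives at most $\frac83l\|\Theta\|^2$: on the kernel of $\pi$ this follows from $m\ge3q-11$, and on the image the term equals $\frac43l\Theta$. By \eqref{e:ThXi} the second term gives a negative number, unless $\Theta=0$. So $\Theta=\Xi=\alpha=0$.

\emph{The case $l=q-1$.} Let $1\notin L$. As $\alpha$ commutes with $K$, \eqref{e:Ka} gives $h=0$. So $\alpha=J_1C$, with $C$ symmetric and commuting with all the $J_i$'s. For $k\in L$, the two expressions for $\cE(J_k)$ give $J_kK\alpha=-2\cN(J_k\alpha)$, that is,
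$$
(mI-(\Tr P)P)\,C=(\Tr C)I-(\Tr PC)P .
$$
Hence $C$ is a scalar. By \eqref{e:rot}, the rotation by $\exp(x\Gamma^0_Z)$ keeps the frame normalized and changes $\alpha$ by $-J_Z$. Performing it beforehand, we can assume that $\alpha\perp J_\z$. So $\alpha=0$.

For the two remaining cases we use the Ricci contraction $\mathrm c$, extended to all linear maps of $\so(\vv)$. It sends $\phi\mapsto\beta\phi\beta'^\top+\beta'\phi\beta^\top$ to $(\Tr\beta)\beta'+(\Tr\beta')\beta-\beta\beta'-\beta'\beta$, and $\phi\mapsto\<\beta,\phi\>\beta'$ to $\beta'^\top\beta$. For an orthogonal complex structure $J$, the first Bianchi identity gives
\begin{equation}\label{e:contr}
\mathrm c\bigl(\cE-J\cE(\cdot)J^\top\bigr)=\Ric\cE-J^\top\cE(J).
\end{equation}
For $J=J_k$ or $J_{ij}$, maps with values in $\cc$ drop out of the left-hand side.

\emph{The case $l=0$.} Again $h=0$, so $\alpha=F\in\cc$. The map $\phi\mapsto\cN[F,\phi]$ is skew-symmetric and preserves $\cc$ and $\cc^\perp$. As $\cE$ is symmetric, it takes values in $\cc$, so $\cE=0$. Then \eqref{e:contr} with $J=J_{12}$ reads $((m+4q-12)I-(\Tr P)P)F=0$. So $F=0$, unless $(m,q)=(4,2)$.

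\emph{The case $l=q$.} With $\alpha'=\alpha-\Theta$, equation \eqref{e:gauss} becomes $\cE(\phi)\equiv\Theta\phi+\phi\Theta+\cN(\alpha'\phi+\phi\alpha'^\top)$. The two expressions for $\cE(J_k)$ give $J_k\Skew(K\alpha')=-2\cN(J_kF)$. The operator $J_kF$ has class $\{k\}$, on which $\cN\ge q-1$. So $F=0$ if $q\ne3$. If $q=3$, this equation and the same one for $J_{ij}$ give $(K+4I)\alpha'=0$, so again $F=0$. Now $\cE(J_k)=0$, and \eqref{e:contr} with $J=J_k$ gives $6(q-1)(h-\Theta)=(m+2q-2)\Theta$. So $h$ is a multiple of $\Theta$.

Thus only $\Theta$ of class $\{1,\dots,q\}$ is left, together with $F\in\cc$ when $(m,q)=(4,2)$. We remove them by the last equation of \eqref{e:ledger}, with $X=V$ a unit vector in $\vv$. From now on $a$ and $B_V'$ denote the coefficients of $x$.

We first find the contribution of $\Theta$ when $\Theta V=\vartheta V$. The map $\phi\mapsto\Theta\phi+\phi\Theta$ annihilates $V\wedge J_kV$, so $\cE(V\wedge J_kV)\in\cc$. Differentiating \eqref{e:hol} in $V$, we then get $E_VJ_kV=0$. By \eqref{e:mixed}, $E_VA=0$ and $E_V=2\vartheta I$ on $\z$. Moreover, $\dot\gamma_V$ is a multiple of $\Gamma^0_V$ minus $\frac12\vartheta\,A\wedge V$. Hence $\dot\gamma_V\cdot B^0$ contributes $-\frac32\vartheta\sum_iZ_i\odot J_iV$ to $B_V'$, and $\Gamma^0_V\cdot E$ contributes $(-1+\frac12)\vartheta\sum_iZ_i\odot J_iV$. The squared norm of the sum is $8q\vartheta^2$, while $4\|a\|^2\ge16q\vartheta^2$. This proves that $\Theta=0$ when $q\ge3$.

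Let $(m,q)=(4,2)$. Then $\Theta^2=\vartheta^2I$ and $F^2=-\varphi^2I$ for some numbers $\vartheta,\varphi$. The operator $F$ contributes nothing to $a$, and it contributes $(\Gamma^0_{FV}\cdot B^0)_V$ to $B_V'$. The squared norm of the latter is $\frac92(\varphi^2+\<FV,J_{12}V\>^2)$, which lies between $\frac92\varphi^2$ and $9\varphi^2$. Adding the equations \eqref{e:ledger} for $V$ and $J_1V$ cancels the cross terms of $F$ and $\Theta$. The operator $a$ acts on $\dd\oplus\mathbb RJ_{12}V$, is even and traceless, and is given on $\dd$ by \eqref{e:mixed}. For an eigenvector $V$ of $\Theta$ we get $4\|a\|^2=96\vartheta^2$, so $80\vartheta^2\le9\varphi^2$. For $\<\Theta V,V\>=0$ we get $4\|a\|^2\le8\vartheta^2$, so $9\varphi^2\le16\vartheta^2$. Hence $\Theta=F=0$.
\end{proof}

By Lemma~\ref{l:one} and Lemma~\ref{l:weights}.1, we can now alternately normalize the frame and raise its order. The domain $U$ does not change, and all the orders lie in $\frac1p\mathbb Z$. So there are frames of arbitrarily high order. By \eqref{e:R}, every scalar curvature invariant of $M$ differs from that of $\s$ by $O(x^\la)$ for all $\la$. Being regular, it is constant on the end, and hence on $M$. By Fact~\ref{f:3}, $M$ is locally homogeneous. As it is complete and simply connected, it is homogeneous. \qed

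\begin{remark}
For $q=2$ and $m\ge8$, the only step which fails is Lemma~\ref{l:half}, whose proof needs three operators $J_i$. To complete the classification in all dimensions, it would suffice to show that \eqref{e:w} implies $N=0$ in this case as well.
\end{remark}

\end{document}
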